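\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\ddbar}{\overline\partial}
\newcommand{\pr}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\sg}{\mathsf g}
\numberwithin{equation}{section}
\title[The Bergman kernel up to a pseudoconvex boundary]{On the semi-classical asymptotic expansion of the Bergman kernel up to a pseudoconvex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We obtain the complete asymptotic expansion of the Bergman kernel of high powers of a positive line bundle near the boundary of a smoothly bounded pseudoconvex domain, without any symmetry assumption, and we calculate its first two coefficients. At strongly pseudoconvex points the expansion is uniform up to the boundary.
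\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and the main result}

Let $M$ be a relatively compact domain with smooth pseudoconvex boundary $X$ in a complex manifold $M'$ of dimension $n\geq1$, and let $L$ be a positive line bundle over $M'$. We write the metric of $L$ locally as $e^{-\varphi}$, and we put $\omega=\frac i2\pr\ddbar\varphi$ and $dv_M=\omega^n/n!$. Let $B_k$ be the orthogonal projection of $L^2(M,L^k)$ onto the holomorphic sections. Its kernel $B_k(z,w)$ is the Bergman kernel, and $\rho_k(w)=B_k(w,w)e^{-k\varphi(w)}$ is the Bergman density.

There are two classical descriptions of this kernel. On compact subsets of $M$, the density $\rho_k$ has an expansion in powers of $k$ with leading term $(k/\pi)^n$. This goes back to Tian, Catlin and Zelditch~\cite{Ti,Ca,Ze}, see also~\cite{Lu,MM}. For fixed $k$ and strongly pseudoconvex $X$, the singularity at the boundary is given by the theorems of Fefferman~\cite{Fe} and Boutet de Monvel--Sj\"ostrand~\cite{BS}. Neither description applies when $k\to\infty$ and $w\to X$ at the same time.

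The problem of finding the expansion in this joint limit has been studied in several special cases.
\begin{itemize}
\item Berman~\cite{Be05} proved upper bounds by model kernels at distance $1/k$ from the boundary. In~\cite{Be10} he obtained leading asymptotics on pseudoconcave domains under a compatibility condition between the curvature and the Levi form.
\item Hsiao--Li--Marinescu~\cite{HLM} obtained an asymptotic expansion, and theirs is the closest result to ours. They assume a holomorphic $\mathbb R$-action which preserves $X$ and lifts to $L$, and they treat the partial kernel formed by a package of high Fourier modes.
\item In dimension one, related polynomial kernels describe random normal matrices with a hard wall. Ameur--Charlier--Cronvall~\cite{ACC} found several terms at the scales $k^{-1/2}$ and $k^{-1}$ in a rotation invariant model, including a term $k\log k$. Cronvall--Wennman~\cite{CW} proved universality of the leading term without symmetry.
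\end{itemize}
As far as we know, the existence of an expansion of the full kernel near a general boundary has remained open, even when $X$ is strongly pseudoconvex. We establish it here.

Our method comes from Hsiao--Shen~\cite{HS}, who calculated the second coefficient of Boutet de Monvel--Sj\"ostrand in two steps. They fix the amplitude by making it independent of the variable transversal to the CR structure, and then they obtain the coefficient from the relation $\Pi=\Pi^2$. We take the same two steps. In~\cite{HS} the expansion is known to exist, while we have to prove that it does. We therefore use the projection relation in the stronger form $B_kf=f$ for every holomorphic $f$. We also use Tian's idea of peak sections~\cite{Ti,Lu}, and the Fourier--Laplace representation familiar from model domains (see for example~\cite{Ha}).

To state the result we need coordinates. Write $z=(z',z_n)$ and $z_n=x+iy$. Holomorphic coordinates centered at $p\in X$, together with a frame of $L$, are called \emph{adapted} if, near $p$,
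\begin{equation}\label{adapted}
\begin{split}
&M=\{r>0\},\qquad r=-2x-\psi(z',y),\qquad \varphi=|z'|^2+2x^2+O(|z|^3),\\
&\psi=\cL(z')+\kappa y^2+O(|y||z'|+|z|^3),\qquad \cL(z')=\sum_{j<n}\ell_j|z_j|^2.
\end{split}
\end{equation}
The numbers $\ell_j\geq0$ are the eigenvalues of the Levi form at $p$. The coordinates are called \emph{normal} if the cubic part of $\varphi$ is $x\,{\rm Re\,}q(z')$ for a holomorphic quadratic form $q$. In that case $\kappa$ is the normal curvature of $X$ in the direction $\pr_y$, which is orthogonal to the complex tangent space. Every point of $M$ near $X$ can be written as
\[w=(0,w_n),\qquad w_n=-s/2,\qquad s>0,\]
in some normal coordinates, and then $s=2\,{\rm dist}(w,X)+O(s^3)$; see Section~\ref{s-coord}.

Fix $\eta_0>0$ with $\eta_0\ell_j\leq\frac12$ on $X$. For $t\geq-\eta_0k$ put $t_\pm=\max(\pm t,0)$ and
\begin{equation}\label{weights}
\begin{split}
&\lambda_j=k+t\ell_j,\qquad D=\prod_{j<n}\lambda_j,\qquad g=\Big(\int_0^\infty e^{-tr-kr^2/2}dr\Big)^{-1},\\
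&\mu=\sqrt k+t_+,\qquad \Lambda=k+t_+\min(1,\ell_1,\ldots,\ell_{n-1}),\qquad \eps=\Lambda^{-1/2}(1+\mu/\Lambda).
\end{split}
\end{equation}
We write $\lambda^\beta=\prod\lambda_j^{\beta_j}$. For a positive weight $m(t,k)$, let $S(m)$ be the space of functions $u(t,k)$ such that
\[|\pr_t^lu|\leq C_l\,m\,\mu^{-l}(1+t_-/\sqrt k)^{N_l},\qquad l=0,1,\ldots,\]
for some constants $C_l,N_l$. The small parameter of the expansion is $\eps$. It is comparable to $(k+t_+)^{-1/2}$ when the Levi form is positive definite. Finally, let
\[\Omega_k=\{z\in M;\ |z|\leq k^{-2/5},\ 4x\leq-r-\cL(z')\}.\]
At a strongly pseudoconvex point there are adapted coordinates in which the last inequality is automatic.

\begin{theorem}\label{main}
In adapted coordinates there are finite sums $a_j(z',s,t)=\sum_{\beta,l}a_{j\beta l}(t)z'^\beta s^l$ and functions $b_j(t)$, $j=0,1,\ldots$, also depending on $k$, with
\[a_{j\beta l}\in S(Dg\,\eps^j\lambda^{\beta/2}\mu^l),\qquad b_j\in S(Dg\,\eps^j),\qquad a_0=b_0=\pi^{-n}Dg,\]
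which have the following property. Let $R_0>0$ and $0<\delta\leq1$. Suppose that $0<s\leq R_0\sqrt{k^{-1}\log k}$ and that one of the following holds:
\[
{\rm(S)}\ \ \ell_j\geq\delta\ \text{for all }j<n,\qquad\qquad{\rm(W)}\ \ s\geq k^{-3/2+\delta}.
\]
Then, for every $N$ and every sufficiently large $J$, we have as $k\to\infty$, uniformly in $p$ and $s$,
\begin{equation}\label{kernel}
\Big\|B_k(\cdot,w)-\int_{-\eta_0k}^\infty e^{t(z_n+\ol w_n)}\sum_{j<J}a_j(z',s,t)\,dt\Big\|_{L^2(\Omega_k,L^k)}=O(k^{-N}).
\end{equation}
The $L^2$ norm of $B_k(\cdot,w)$ outside $\{|z|\leq k^{-2/5}\}$ is $O(k^{-N})$, and
\begin{equation}\label{density}
\rho_k(w)=\int_{-\eta_0k}^\infty e^{-ts-ks^2/2}\sum_{j<J}b_j(t)\,dt+O\big(k^{-N}s^{-(n+1)/2}\big).
\end{equation}
In normal coordinates, with primes on $D$ and $g$ denoting derivatives in $t$,
\begin{equation}\label{b1}
b_1=\frac1{\pi^n}\Big(kD'g'+\frac\kappa2D\,(g'^2-gg'')-\frac\kappa4D''g^2\Big).
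\end{equation}
\end{theorem}

The upper bound on $s$ describes the layer in which the boundary matters. Farther inside, a ball of radius $R\sqrt{k^{-1}\log k}$ with $R$ large fits in $M$, and the usual peak section method applies. In case (S) the theorem covers the whole layer. In case (W) it needs no assumption on the Levi form beyond pseudoconvexity, not even finite type. We do not treat $s<k^{-3/2+\delta}$ at degenerate points, and we do not claim that the remainders are smooth up to $X$.

\begin{corollary}\label{cor}
Use normal coordinates, and put $\sg(\tau)=e^{-\tau^2/2}/\int_\tau^\infty e^{-u^2/2}du$.
\begin{enumerate}
\item In case {\rm(S)}, uniformly for $0<s\leq R_0\sqrt{k^{-1}\log k}$,
\[\rho_k(w)=\frac{1+O(k^{-1/2}\log^Ck)}{\pi^n}\int_{-\eta_0k}^\infty e^{-ts-ks^2/2}\,g(t)\prod_{j<n}(k+t\ell_j)\,dt.\]
\item If $s=\xi/\sqrt k$, then $\rho_k(w)\sim\pi^{-n}\sum_{j\geq0}k^{n-j/2}H_j(p,\xi)$, where
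\[H_0=\int_{\mathbb R}e^{-\tau\xi-\xi^2/2}\sg\,d\tau,\qquad
H_1=\int_{\mathbb R}e^{-\tau\xi-\xi^2/2}\sg^2\Big(\sum_{j<n}\ell_j+\frac\kappa2(1-\sg')\Big)d\tau.\]
\item If $s=\xi/k$, then
\[\rho_k(w)=\frac{k^{n+1}}{\pi^n}\int_0^\infty e^{-u\xi}\,u\prod_{j<n}(1+u\ell_j)\,du+\frac{k^n\log k}{2\pi^n}+O(k^n).\]
\end{enumerate}
Statements {\rm(2)} and {\rm(3)} hold uniformly for all $p\in X$ and for $\xi$ in compact subsets of $(0,\infty)$.
\end{corollary}

In particular, at distance $1/k$ from the boundary the full Bergman density never has an expansion in pure powers of $k$.

\section{Preliminaries}

\subsection{Notation and the $L^2$ estimate}
We write $(\cdot|\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(M,L^k)$, and $dv$ for Lebesgue measure. Near $p$, sections are identified with functions by means of the frame. Thus $B_k(\cdot,w)$ is the holomorphic section with $(f|B_k(\cdot,w))=f(w)$ for all holomorphic $f\in L^2(M,L^k)$. The letters $\alpha,\beta,\sigma,\sigma'$ denote multi-indices in the variables $z'$. The notation $u\asymp v$ means $C^{-1}v\leq u\leq Cv$, and $k$ is always large.

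The only global result we use is H\"ormander's estimate on a smoothly bounded pseudoconvex domain (see~\cite{Ho} and~\cite[Section 1.4]{MM}): for large $k$,
\begin{equation}\label{hormander}
\|u-B_ku\|\leq Ck^{-1/2}\|\ddbar u\|\qquad\text{whenever }u,\ \ddbar u\in L^2.
\end{equation}

\subsection{Adapted coordinates}\label{s-coord}
Take K\"ahler normal coordinates at $p$ in which $\pr_x$ is the outer normal, and a frame with $\varphi=|z|^2+{\rm Re\,}z_n^2+O(|z|^4)$. Then $M=\{2x+\psi(z',y)<0\}$ with $\psi=O(|z|^2)$. Adding a holomorphic quadratic form in $z'$ to $z_n$ removes the pluriharmonic part of the quadratic term of $\psi(z',0)$. A unitary change of $z'$ diagonalizes the rest. The resulting coordinates are adapted and normal.

Neither change moves the $x$-axis. K\"ahler normal coordinates can be chosen to depend smoothly on $p$ locally, so these axes fill a collar of $X$ by the inverse function theorem. In the original coordinates the metric is Euclidean up to $O(|z|^2)$, which gives $s=2\,{\rm dist}(w,X)+O(s^3)$.

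In case (S), the substitution $z_n\mapsto z_n-Cz_n^2$ preserves the axis and adds $2C$ to $\kappa$. For large $C$ it gives adapted coordinates with $\psi\geq\cL/2$, and then $\Omega_k=M\cap\{|z|\leq k^{-2/5}\}$.

All our estimates are uniform over any family of adapted coordinates which is bounded in $\mathcal C^\infty$.

\subsection{Symbols}
Put $m_j=g\int_0^\infty r^je^{-tr-kr^2/2}dr$. Differentiation and integration by parts give
\begin{equation}\label{moments}
g'=m_1g,\quad m_j'=m_1m_j-m_{j+1},\quad t+km_1=g,\quad tm_j+km_{j+1}=jm_{j-1}\ \ (j\geq1).
\end{equation}
We also note that
\begin{equation}\label{compare}
k\leq\Lambda\leq\mu^2,\qquad\Lambda\leq2\lambda_j,\qquad\ell_j\mu\leq C\lambda_j.
\end{equation}

\begin{lemma}\label{symbols}
We have $g\asymp\mu$ for $t\geq0$ and $g\asymp\sqrt k\,e^{-t^2/2k}$ for $t\leq0$. Moreover,
\[t\in S(\mu),\qquad\lambda_j^{\pm1}\in S(\lambda_j^{\pm1}),\qquad m_j\in S(\mu^{-j}),\qquad g^{\pm1}\in S(g^{\pm1}).\]
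\end{lemma}

\begin{proof}
For $t\geq0$, rescaling $r$ by $\mu$ gives $\int_0^\infty r^je^{-tr-kr^2/2}dr\asymp\mu^{-j-1}$. For $t\leq0$, the exponential is $e^{t^2/2k}$ times a Gaussian with center $t_-/k\geq0$ and variance $1/k$. This gives the size of $g$ and the bound $m_j\leq C_j\mu^{-j}(1+t_-/\sqrt k)^j$. The bounds on derivatives follow from \eqref{moments} and \eqref{compare}.
\end{proof}

\section{The asymptotic expansion and the calculation of its coefficients}

In this section we prove Theorem~\ref{main}. We first find the coefficients formally. Then we show that the resulting section satisfies the projection relation up to a small error.

\subsection{Normal form of the amplitude}
We look for $B_k(\cdot,w)$ in the form
\begin{equation}\label{ansatz}
F[c](z)=\sum_\beta z'^\beta\int e^{tz_n}\,\ol{c_\beta(t)}\,dt,
\end{equation}
where $c=(c_\beta)$ is a finite family. As in~\cite{HS}, the amplitude is taken independent of the transversal variable: a factor $z_n$ can always be exchanged for a derivative in $t$.

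To pair \eqref{ansatz} with a holomorphic function, we eliminate $\ol z_n=-z_n-r-\psi$. For fixed $(z',r)$, the variable $\zeta=z_n$ runs over the curve $\zeta=-\frac12(r+\psi(z',y))+iy$, and $d\zeta=i(1+i\psi_y/2)\,dy$. Write $dv_M=\Delta\,dv$, so that $\Delta(0)=1$. Then
\begin{equation}\label{measure}
e^{t\ol z_n-k\varphi}\,dv_M=\frac1{2i}\,e^{-t\zeta}\,We^P\,d\zeta\,dr\,dv(z'),
\end{equation}
where
\begin{equation}\label{WP}
\begin{split}
W&=\exp\Big(-tr-\frac{kr^2}2-\sum_{j<n}\lambda_j|z_j|^2\Big),\\
P&=-t(\psi-\cL)-k\Big(\varphi-|z'|^2-\frac{r^2}2\Big)+\log\frac{\Delta}{1+i\psi_y/2}.
\end{split}
\end{equation}

The functions $z',\ol z',\zeta,r$ have independent differentials at $0$, so every smooth function has a unique Taylor series in them. In particular $iy=\zeta+r/2+O(|z|^2)$. We expand $P$ in this way and assign an \emph{order} to each term. If $\mathfrak m$ is a monomial of degree $d$ in $z',\ol z',\zeta,r$, then
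\begin{itemize}
\item $\mathfrak m$ has order $d$, and $k\mathfrak m$ has order $d-2$;
\item $t\mathfrak m$ has order $d-1$ if $\mathfrak m$ contains $\zeta$ or $r$, and order $d-2$ otherwise.
\end{itemize}
By \eqref{adapted}, all terms of $P$ have order at least one. Let $P_j$ be the sum of the terms of order $j$. It has degree at most $j+2$ in $z',\ol z',\zeta,r$. Define polynomials $E_j=\sum_mE_{jm}\zeta^m$, with $E_{jm}$ independent of $\zeta$, by the formal identity
\[\exp\sum_{j\geq1}\epsilon^jP_j=\sum_{j\geq0}\epsilon^jE_j.\]
Every monomial $k^at^bz'^\sigma\ol z'^{\sigma'}\zeta^mr^l$ occurring in $P_j$ or $E_j$ satisfies
\begin{equation}\label{gain}
k^a\mu^{b-m-l}\lambda^{-(\sigma+\sigma')/2}\leq C\eps^j.
\end{equation}
Indeed, by \eqref{compare}, the left side is $O(\Lambda^{-j/2})$ for the first three kinds of terms of $P_j$, and it is $O(\mu\Lambda^{-1-j/2})$ for the last kind. The bound is preserved under products.

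Since $\int\zeta e^{-t\zeta}u\,dt=\int e^{-t\zeta}u'\,dt$ for compactly supported $u$, formula \eqref{measure} leads to the operators
\begin{equation}\label{G}
(G_jc)_\alpha=\pi\sum_{\beta,m}\pr_t^m\Big(c_\beta\int_{\mathbb C^{n-1}}\int_0^\infty z'^\alpha\ol z'^\beta E_{jm}W\,dr\,dv(z')\Big).
\end{equation}
The first of them is diagonal and invertible:
\[(G_0c)_\alpha=\frac{\pi^n\alpha!}{Dg\,\lambda^\alpha}\,c_\alpha.\]

\subsection{Recursive formula for the coefficients}
Let $\mathcal V_j$ be the space of finite families of finite sums
\[v_\alpha=e^{-ts/2}\sum_ls^lv_{\alpha l}(t),\qquad v_{\alpha l}\in S(\eps^j\lambda^{-\alpha/2}\mu^l),\]
and let $\mathcal U_j=G_0^{-1}\mathcal V_j$.

\begin{lemma}\label{mapping}
We have $G_i\,\mathcal U_j\subset\mathcal V_{i+j}$.
\end{lemma}

\begin{proof}
For a monomial of $E_i$ written as in \eqref{gain}, the integral in \eqref{G} vanishes unless $\alpha+\sigma=\beta+\sigma'$. In that case it is a constant multiple of
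\[k^at^b\lambda^{-(\alpha+\beta+\sigma+\sigma')/2}\,m_l/(Dg).\]
So only finitely many $\alpha$ occur. After conjugation by $e^{-ts/2}$, the operator $\pr_t$ becomes $\pr_t-s/2$, which multiplies the weights in the definition of $\mathcal V_j$ by $\mu^{-1}$. Now use Lemma~\ref{symbols} and \eqref{gain}.
\end{proof}

We shall see that the projection relation takes the form $\sum_jG_jc=v$, where $v_0=e^{tw_n}=e^{-ts/2}$ and $v_\alpha=0$ for $\alpha\neq0$. This equation has exactly one solution order by order:
\begin{equation}\label{recursion}
c^{(0)}=G_0^{-1}v,\qquad c^{(j)}=-G_0^{-1}\sum_{i=1}^jG_ic^{(j-i)}\in\mathcal U_j.
\end{equation}
We define
\[a_j=e^{ts/2}\sum_\beta\ol{c^{(j)}_\beta}\,z'^\beta.\]
These have the symbol properties stated in Theorem~\ref{main}. By \eqref{moments}, each $a_{j\beta l}/(Dg)$ is a polynomial in $k$, $t$, the $\lambda_i^{-1}$ and the $m_i$. Its coefficients depend only on finite jets of $\varphi$ and $\psi$ at $0$.

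\subsection{Localization in frequency}
Fix $N$. Choose $A_0\geq4R_0$ with $A_0^2\geq16(N+n+2)$, and put $T=A_0\sqrt{k\log k}$. Then $s\leq T/4k$. We shall choose $J$ large, and afterwards a further large constant $A$. Constants $C$ may depend on all of these, but the exponents must be followed more carefully:
\begin{itemize}
\item exponents written $C_1$, and small constants written $\eta$, are independent of $J$ and $A$;
\item exponents written $C_2$ are independent of $A$.
\end{itemize}
Put $G=\sum_{j<J}G_j$, $E=\sum_{j<J}E_j$ and $c=\sum_{j<J}c^{(j)}$. Then
\begin{equation}\label{residual}
Gc=v+e,\qquad e\in\mathcal V_J+\cdots+\mathcal V_{2J}.
\end{equation}

Let $\mu_\nu=2^\nu\sqrt k$ for $\nu\geq0$. Choose smooth functions $\Theta_\nu(t)$ increasing from $0$ to $1$, with $\Theta_\nu^{(m)}=O(\mu_\nu^{-m})$ and
\[{\rm supp\,}\Theta_0'\subset[-T-\sqrt k,-T],\qquad{\rm supp\,}\Theta_\nu'\subset[\mu_\nu/2,\mu_\nu]\quad(\nu\geq1).\]
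The function $\theta_\nu=\Theta_\nu-\Theta_{\nu+1}$ is supported in the interval $I_\nu$, where $I_0=[-T-\sqrt k,2\sqrt k]$ and $I_\nu=[\mu_\nu/2,2\mu_\nu]$ for $\nu\geq1$.

In case (S) we use all $\nu\geq0$ and put $\gamma=1/2$. In case (W) we use only those $\nu$ with $\mu_\nu\leq k^{3/2-\delta/2}$ and put $\gamma=\delta/3$. Set
\[Q=Q_\nu=k+\mu_\nu,\qquad Y=Y_\nu=Q^{\gamma/10}/\mu_\nu.\]
In both cases $\eps\leq CQ^{-\gamma}$ on $I_\nu$, and $\sum_\nu Q_\nu^{-N-1}=O(k^{-N})$. On $I_\nu$ we have $\mu\asymp\mu_\nu$ and $\lambda_j\asymp k+\mu_\nu\ell_j$, and we do not distinguish these quantities in estimates.

For every $l$ we have $e^{-ts/2}(1+\mu s)^l(1+t_-/\sqrt k)^l\leq C_lQ^{C_1}$ on $I_\nu$. Hence, on $I_\nu$,
\begin{equation}\label{cbounds}
|\pr_t^m(\theta_\nu c_\beta)|\leq C_mQ^{C_1}Dg\,\lambda^{\beta/2}\mu^{-m},\qquad|e_\alpha|\leq CQ^{C_1-\gamma J}\lambda^{-\alpha/2}.
\end{equation}

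Let $\chi$ be a smooth cut-off function on $[0,\infty)$, equal to $1$ on $[0,1]$ and supported in $[0,2)$. Define
\[
\begin{split}
&\cN=\mu_\nu r+kr^2+\sum_{j<n}(k+\mu_\nu\ell_j)|z_j|^2,\qquad\cB=\{r>0,\ \cN\leq2A\log Q,\ |y|\leq3Y\},\\
&\chi_\nu=\chi\Big(\frac{\cN}{A\log Q}\Big)\chi\Big(\frac{|y|}Y\Big),\qquad F_\nu=F[\theta_\nu c],\qquad F=\sum_\nu\chi_\nu F_\nu.
\end{split}
\]
The set $\cB$ lies in $\{|z|\leq k^{-2/5}\}$, where $k\varphi=k|z'|^2+2kx^2+O(1)$. The sum defining $F$ is locally finite in $M$. It converges in $L^2$ because $c$ contains the factor $e^{-ts/2}$.

On $\cB$, the quantities $\lambda_j^{1/2}|z_j|$, $\mu|\zeta|$ and $\mu r$ are $O(Q^{\gamma/10})$, and $|t|\leq C\mu\log Q$ on $I_\nu$. Since $P_j$ has degree at most $3j$, \eqref{gain} gives $P_j=O(Q^{-\gamma j/2})$. The same count applies to the Taylor remainder $(|t|+k)O(|z|^{J+2})$, and to $\mu(\psi-\cL)$. Thus, on $\cB$ and for $t\in I_\nu$,
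\begin{equation}\label{box}
P=O(1),\qquad e^P=E+O(Q^{-\gamma J/2}),\qquad\psi=\cL+o(1/\mu),\qquad\cL\leq CQ^{-1}\log Q.
\end{equation}

\begin{lemma}\label{cutoff}
If $A$ is large enough, then $|\ddbar F|e^{-k\varphi/2}=O(k^{-N})$ on $M$, and
\[\Big|F-\int_{-\eta_0k}^\infty e^{t(z_n+\ol w_n)}\sum_{j<J}a_j\,dt\Big|\,e^{-k\varphi/2}=O(k^{-N})\quad\text{on }\Omega_k.\]
\end{lemma}

\begin{proof}
For $t\in I_\nu$ we have
\begin{equation}\label{decay}
W\leq CQ^{C_1}e^{-\eta\cN}\ \text{ for all }z'\text{ and }r>0,\qquad|e^{tz_n}|^2e^{-k\varphi}\leq CQ^{C_1}e^{-\eta\cN}\ \text{ on }\cB\cup\Omega_k.
\end{equation}
For $\nu\geq1$ the first bound follows from $t\geq\mu_\nu/2$. For $\nu=0$ it follows from $|t|r\leq kr^2/4+4T^2/k$. The second bound follows from the first on $\cB$, since $P=O(1)$. On $\Omega_k$ it is proved in the same way as the first, using $4x\leq-r-\cL$.

Integration by parts in $t$ and \eqref{cbounds} give
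\[|F_\nu|\leq C_mQ^{C_2}(1+\mu|z_n|)^{-m}\sup_{t\in I_\nu}|e^{tz_n}|\qquad\text{for all }m.\]
Where $\chi_\nu$ is not locally equal to $1$, either $\cN\geq A\log Q$ or $\mu_\nu|z_n|\geq Q^{\gamma/10}$. At such points of $\cB\cup\Omega_k$ we get $|F_\nu|e^{-k\varphi/2}=O(Q^{-N-2})$ for large $A$. Since $F_\nu$ is holomorphic and $|d\chi_\nu|\leq CQ$, the first assertion follows. We may also remove the factors $\chi_\nu$ on $\Omega_k$.

It remains to restore the omitted frequencies. For $t\leq-T$ we have
\[|e^{tz_n}|e^{-kx^2}\leq e^{t^2/4k},\qquad e^{-ts/2}\leq e^{t^2/8k},\qquad g\leq C\sqrt k\,e^{-t^2/2k}.\]
The powers of $\lambda_j^{1/2}z_j$ are absorbed by $e^{-k|z'|^2/2}$, and the powers of $\mu s$ and $t/\sqrt k$ by $e^{-t^2/16k}$. So these frequencies contribute $O(k^{n+1}e^{-T^2/16k})=O(k^{-N})$. In case (W), the omitted high frequencies satisfy $ts\geq\eta t^{\delta/3}$. Since $x<0$ on $\Omega_k$, they contribute $O(k^{-\infty})$.
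\end{proof}

\subsection{The projection relation}
Let $f\in L^2(M,L^k)$ be holomorphic, and let $\sum f_\alpha(\zeta)z'^\alpha$ be its Taylor series in $z'$. For $\zeta=x+iy$ with $-\frac12k^{-2/5}\leq x\leq-1/\mu_\nu$ and $|y|\leq2Y$ we have
\begin{equation}\label{cauchy}
|f_\alpha(\zeta)|\leq C_\alpha Q^n\lambda^{\alpha/2}e^{kx^2}\|f\|.
\end{equation}
Indeed, by \eqref{box}, the polydisc with center $(0,\zeta)$ and radii $\eta\lambda_j^{-1/2}$, $\eta/\mu$ lies in $M$. On it $k\varphi=2kx^2+4kx\,{\rm Re}(z_n-\zeta)+O(1)$. So \eqref{cauchy} is the Cauchy estimate for $fe^{-2kx(z_n-\zeta)}$.

Let $\Gamma_\nu$ be the segment $\{x=-\varsigma/\mu_\nu,\ |y|\leq Y_\nu\}$, oriented upwards. We choose $\varsigma\in[1,2]$ so that $w_n$ lies on none of these segments. For a finite family $u=(u_\alpha)$ supported in $I_\nu$, put
\[\mathcal I_\nu(u)=\frac1{2\pi i}\sum_\alpha\int_{\Gamma_\nu}f_\alpha(\zeta)\int e^{-t\zeta}u_\alpha(t)\,dt\,d\zeta.\]
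Both $e^{-t\zeta}$ and $e^{kx^2}$ are bounded here, so \eqref{cauchy} gives
\begin{equation}\label{Ibound}
|\mathcal I_\nu(u)|\leq CQ^{n+1}\|f\|\sum_\alpha\sup\lambda^{\alpha/2}|u_\alpha|.
\end{equation}

\begin{proposition}\label{pairing}
If $J$ and then $A$ are large enough, then
\[(f|\chi_\nu F_\nu)=\mathcal I_\nu\big(G(\theta_\nu c)\big)+O(Q^{-N-1})\|f\|.\]
\end{proposition}

\begin{proof}
\emph{Step 1: Taylor expansion.} Write $(f|\chi_\nu F_\nu)$ by means of \eqref{measure}, and replace $e^P$ by $E$. By \eqref{box},
\[\int_{\cB}|z'^\beta e^{tz_n}|^2e^{-k\varphi}dv_M\leq C\lambda^{-\beta}(Dg)^{-1}.\]
So by \eqref{cbounds} and the Cauchy--Schwarz inequality, the error is $O(Q^{C_1-\gamma J/2})\|f\|$. This is admissible for large $J$. We are left with
\begin{equation}\label{step1}
\frac1{2i}\iint\chi\Big(\frac\cN{A\log Q}\Big)\int\chi\Big(\frac{|y|}Y\Big)f(z',\zeta)\,\mathcal K\,d\zeta\,dr\,dv(z'),\qquad
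\mathcal K=\sum_\beta\ol z'^\beta\int e^{-t\zeta}\theta_\nu c_\beta WE\,dt.
\end{equation}
The inner integral is over the curve determined by $(z',r)$. For fixed $(z',r)$, the function $\mathcal K$ is entire in $\zeta$.

\emph{Step 2: straightening the curves.} Put $d=\sup_{\cB}|\psi|+1/\mu_\nu$ and $R=\sup_{\cB}r$. We move each curve to the line $x=-d$. Since $r>0$ on the curve and on the line, the region between them lies in $M$.

By \eqref{box}, $d\leq CQ^{-1}\log Q+2/\mu_\nu$. Also $\mu_\nu R+kR^2\leq2A\log Q$. Hence, for $|x|\leq R+d$ and $t\in I_\nu$,
\[|tx|+\mu|x|+kx^2\leq C\log Q.\]
This has two consequences. First, the integral of $|f|$ over the region swept out is at most $CQ^C\|f\|$. Second, the $m$-th derivative in $t$ of $e^{-tx}\theta_\nu c_\beta WE$ is at most $C_mQ^C\mu^{-m}$, with the exponent $C$ independent of $m$. Integrating by parts against $e^{-ity}$, we get
\begin{equation}\label{ends}
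\mathcal K=O(Q^{-\infty})\qquad\text{for }|x|\leq R+d,\ \ Y\leq|y|\leq2Y.
\end{equation}
By Stokes' theorem, moving the curves changes \eqref{step1} only by an integral of $f\mathcal K\,d\chi(|y|/Y)\wedge d\zeta$. This is $O(Q^{-\infty})\|f\|$.

\emph{Step 3: orthogonality.} For $\zeta$ on the line $x=-d$ with $|y|\leq2Y$, the function $f(\cdot,\zeta)$ is holomorphic near the closed ellipsoid in which $z'$ varies. So we may insert its Taylor series. The functions $W$ and $\cN$ are invariant under the rotations of each $z_j$, $j<n$, and therefore only finitely many terms survive.

By \eqref{cauchy} and \eqref{ends}, we may now remove $\chi(|y|/Y)$ and move the line to $\Gamma_\nu$, with error $O(Q^{-\infty})\|f\|$. We then exchange each factor $\zeta$ in $E$ for $\pr_t$. The result is $\mathcal I_\nu(\widetilde G(\theta_\nu c))$, where $\widetilde G$ is defined like $G$ with the extra factor $\chi(\cN/(A\log Q))$ in the integrals \eqref{G}.

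By \eqref{decay} and \eqref{cbounds}, $(G-\widetilde G)(\theta_\nu c)=O(Q^{C_2-\eta A})$. Taking $A$ large and using \eqref{Ibound} completes the proof.
\end{proof}

\begin{proposition}\label{reproducing}
If $J$ and then $A$ are large enough, then $(f|F)=f(w)+O(k^{-N})\|f\|$.
\end{proposition}

\begin{proof}
By \eqref{residual}, $G(\theta_\nu c)=\theta_\nu v+[G,\theta_\nu]c+\theta_\nu e$. By \eqref{cbounds} and \eqref{Ibound}, $\mathcal I_\nu(\theta_\nu e)=O(Q^{-N-1})\|f\|$ for large $J$. To sum the other two terms, put
\[K_\nu(\zeta)=\frac{f_0(\zeta)}{\zeta-w_n}\int e^{-t(\zeta-w_n)}\Theta_\nu'(t)\,dt+\sum_\alpha f_\alpha(\zeta)\int e^{-t\zeta}\big([G,\Theta_\nu]c\big)_\alpha\,dt.\]
Both integrals are over ${\rm supp\,}\Theta_\nu'$. The function $K_\nu$ is holomorphic except for at most a simple pole at $w_n$, with residue $f(w)$. Since $\theta_\nu=\Theta_\nu-\Theta_{\nu+1}$, an integration by parts gives
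\[\mathcal I_\nu\big(\theta_\nu v+[G,\theta_\nu]c\big)=\frac1{2\pi i}\int_{\Gamma_\nu}(K_\nu-K_{\nu+1})\,d\zeta.\]
Let $\Gamma_{-1}=\{x=-T/2k,\ |y|\leq Y_0\}$. The sum of these terms over $0\leq\nu\leq\nu_1$ is
\begin{equation}\label{telescope}
\frac1{2\pi i}\Big[\int_{\Gamma_{-1}}K_0\,d\zeta+\sum_{\nu=0}^{\nu_1}\Big(\int_{\Gamma_\nu}-\int_{\Gamma_{\nu-1}}\Big)K_\nu\,d\zeta-\int_{\Gamma_{\nu_1}}K_{\nu_1+1}\,d\zeta\Big].
\end{equation}

On $\Gamma_{-1}$, we use \eqref{cauchy}, Lemma~\ref{mapping} and $s\leq T/4k$ to get
\[|K_0|\leq Ck^{n+1}e^{T^2/4k}e^{-T(T/2k-s/2)}\|f\|\leq Ck^{n+1}e^{-T^2/8k}\|f\|=O(k^{-N})\|f\|.\]

Once $\mu_{\nu_1}s\geq8$, the last integral in \eqref{telescope} is at most $CQ_{\nu_1}^Ce^{-\mu_{\nu_1}s/4}\|f\|$. In case (S) this tends to $0$ as $\nu_1\to\infty$. In case (W) we let $\nu_1$ be the largest index in use. Then $\mu_{\nu_1}s\geq k^{\delta/2}/2$, and the integral is $O(k^{-\infty})\|f\|$.

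In each middle term, join $\Gamma_{\nu-1}$ and $\Gamma_\nu$ into a closed contour by arcs in $Y_\nu\leq|y|\leq2Y_\nu$. On these arcs $K_\nu=O(Q_\nu^{-\infty})\|f\|$, by \eqref{cauchy} and integration by parts in $t$. The segments $\Gamma_{-1},\Gamma_0,\ldots,\Gamma_{\nu_1}$ are ordered from left to right, and $w_n$ lies between exactly one consecutive pair. By the residue theorem, the middle terms contribute $f(w)+O(k^{-\infty})\|f\|$. Together with Proposition~\ref{pairing}, this proves the assertion.
\end{proof}

\begin{proof}[Proof of \eqref{kernel} and \eqref{density}]
Proposition~\ref{reproducing} holds for every holomorphic $f\in L^2(M,L^k)$, so $\|B_kF-B_k(\cdot,w)\|=O(k^{-N})$. By Lemma~\ref{cutoff} and \eqref{hormander}, $\|F-B_kF\|=O(k^{-N})$. Thus $u=F-B_k(\cdot,w)$ has norm $O(k^{-N})$. The second part of Lemma~\ref{cutoff} now gives \eqref{kernel}. The estimate outside $\{|z|\leq k^{-2/5}\}$ follows because $F$ vanishes there.

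Let $U\subset M$ be the polydisc with center $w$ and radii $\eta\sqrt{s/k},\ldots,\eta\sqrt{s/k},\eta s$. Rescaling the interior estimate for $\ddbar$ on the unit polydisc gives
\[|u(w)|\leq C\,{\rm vol}(U)^{-1/2}\Big(\int_U|u|^2dv\Big)^{1/2}+C\sup_U|\ddbar u|.\]
On $U$ we have $e^{k\varphi}\leq Ck^{R_0^2}$. Since $N$ is arbitrary, $u(w)=O(k^{-N}s^{-(n+1)/2})$. As $w\in\Omega_k$, we obtain
\begin{equation}\label{prediagonal}
\rho_k(w)=e^{-k\varphi(w)}\int_{-\eta_0k}^\infty e^{-ts}\sum_{j<J}a_j(0,s,t)\,dt+O\big(k^{-N}s^{-(n+1)/2}\big).
\end{equation}

It remains to make the amplitude independent of $s$. Since $\varphi(w)=s^2/2+O(s^3)$, Taylor's formula gives
\[e^{-k\varphi(w)}=e^{-ks^2/2}\Big(\sum_{i<J}s^ip_i(ks^2)+O\big(s^J(1+ks^2)^J\big)\Big),\]
with polynomials $p_i$ and $p_0=1$. Write
\[\sum_{i=0}^js^ip_i(ks^2)\,a_{j-i}(0,s,t)=\sum_ls^lb_{jl}(t),\qquad b_j={\rm Re}\sum_l\pr_t^lb_{jl}.\]
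By \eqref{compare}, $b_{jl}\in S(Dg\,\eps^j\mu^l)$, and so $b_j\in S(Dg\,\eps^j)$.

In \eqref{prediagonal}, the products of total order at least $J$ and the Taylor remainder contribute $O(Q^{C_1-\gamma J})$ on each $I_\nu$. The frequencies outside the $I_\nu$ are negligible as in Lemma~\ref{cutoff}. Finally, integration by parts replaces $s^lb_{jl}$ by $\pr_t^lb_{jl}$. The boundary terms at $t=-\eta_0k$ are exponentially small by Lemma~\ref{symbols}. Taking real parts gives \eqref{density}.
\end{proof}

\subsection{Calculation of the second coefficient}
Let the coordinates be normal. Then $\Delta=1+O(|z|^2)$. Also $\varphi(w)=s^2/2+O(s^4)$, so $p_1=0$.

The family $c^{(0)}$ has only the component $\beta=0$. Hence only the monomials of $E_1=P_1$ with $\sigma=\sigma'$ contribute to $(G_1c^{(0)})_0$. We use
\[iy=\zeta+\frac r2+O(|z|^2),\qquad2x^2-\frac{r^2}2=r\psi+O(|z|^4)\]
in \eqref{WP}, and find that the sum of these monomials is
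\[\kappa(t+kr)\Big(\zeta+\frac r2\Big)^2-\kappa\Big(\zeta+\frac r2\Big)-kr\cL(z').\]
Average this expression with the weight $W$. By \eqref{moments}, the averages of $t+kr$, $(t+kr)r$ and $(t+kr)r^2$ are $g$, $1$ and $2m_1$. The average of $\cL$ is $\sum\ell_j/\lambda_j=D'/D$. So the result is $\kappa g\zeta^2-km_1D'/D$, and
\[(G_1c^{(0)})_0=\kappa\,\pr_t^2\big(ge^{-ts/2}\big)-km_1\frac{D'}De^{-ts/2}.\]
By \eqref{recursion} and $g'=m_1g$,
\[\pi^na_1(0,s,t)=kD'g'-\kappa Dg\Big(g''-sg'+\frac{s^2}4g\Big).\]
Exchanging $s$ for $\pr_t$, we get
\[\pi^nb_1=kD'g'-\kappa\Big(Dgg''-(Dgg')'+\frac14(Dg^2)''\Big).\]
This simplifies to \eqref{b1}, and Theorem~\ref{main} is proved.

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) The frequencies $t\leq-T$ contribute $O(k^{-N})$ to \eqref{density}. For $t\geq-T$ and $1\leq j<J$ we have $|b_j|\leq Ck^{-1/2}(\log k)^Cb_0$. Moreover $b_0\geq\eta t^n$ for $t>0$, so the leading integral is at least $\eta k^{-R_0^2}s^{-n-1}$. This absorbs the remainders when $N$ is large.

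(2) Condition (W) holds. Put $t=\sqrt k\,\tau$. Then $g=\sqrt k\,\sg(\tau)$ and $\lambda_j=k(1+k^{-1/2}\tau\ell_j)$, and $k^{i/2}m_i$ is a function of $\tau$ of polynomial growth. Each $b_j/(Dg)$ is a polynomial in $k,t,\lambda_i^{-1},m_i$. So it has an expansion in powers of $k^{-1/2}$, with coefficients and remainders of polynomial growth in $\tau$. By the symbol estimate, this expansion starts no earlier than $k^{-j/2}$. Since $e^{-\tau\xi}\sg(\tau)$ decays exponentially, we may integrate term by term. The formulas for $H_0$ and $H_1$ follow from \eqref{b1} and the identities
\[\sg'+\tau\sg=\sg^2,\qquad\sg'^2-\sg\sg''=\sg^2(1-\sg').\]

(3) Again (W) holds, and $e^{-ks^2/2}=1+O(1/k)$. The frequencies $t\leq\sqrt k$ contribute $O(k^n)$. For $t\geq\sqrt k$, formula \eqref{b1} gives $b_1=O(D)$, and $\eps\leq Ck^{-1/2}(1+t/k)$. Hence the $b_j$ with $j\geq1$ contribute $O(k^n)$. By \eqref{moments},
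\[g=t+\frac kt(1-km_2)=t+\frac kt+O(k^2t^{-3})\qquad(t\geq\sqrt k).\]
In the integral of $e^{-ts}b_0$, the first term gives the leading term up to $O(k^n)$, and the last term gives $O(k^n)$. The middle term gives
\[\frac{k^n}{\pi^n}\int_{k^{-1/2}}^\infty e^{-u\xi}\prod_{j<n}(1+u\ell_j)\,\frac{du}u=\frac{k^n\log k}{2\pi^n}+O(k^n).\qedhere\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACC} Y. Ameur, C. Charlier and J. Cronvall, \emph{Random normal matrices: eigenvalue correlations near a hard wall}, J. Stat. Phys. 191 (2024).
\bibitem{Be05} R. Berman, \emph{Holomorphic Morse inequalities on manifolds with boundary}, Ann. Inst. Fourier 55 (2005).
\bibitem{Be10} R. Berman, \emph{Bergman kernels and equilibrium measures for polarized pseudo-concave domains}, Internat. J. Math. 21 (2010).
\bibitem{BS} L. Boutet de Monvel and J. Sj\"ostrand, \emph{Sur la singularit\'e des noyaux de Bergman et de Szeg\H{o}}, Ast\'erisque 34--35 (1976).
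\bibitem{Ca} D. Catlin, \emph{The Bergman kernel and a theorem of Tian}, in Analysis and geometry in several complex variables, Birkh\"auser, 1999.
\bibitem{CW} J. Cronvall and A. Wennman, \emph{A direct approach to soft and hard edge universality for random normal matrices}, arXiv:2511.18628.
\bibitem{Fe} C. Fefferman, \emph{The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. 26 (1974).
\bibitem{Ha} F. Haslinger, \emph{Bergman and Hardy spaces on model domains}, Illinois J. Math. 42 (1998).
\bibitem{Ho} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\ddbar$ operator}, Acta Math. 113 (1965).
\bibitem{HLM} C.-Y. Hsiao, X. Li and G. Marinescu, \emph{Semi-classical asymptotics of partial Bergman kernels on $\mathbb R$-symmetric complex manifolds with boundary}, arXiv:2208.12412.
\bibitem{HS} C.-Y. Hsiao and W.-C. Shen, \emph{On the second coefficient of the asymptotic expansion of Boutet de Monvel--Sj\"ostrand}, arXiv preprint, December 2020.
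\bibitem{Lu} Z. Lu, \emph{On the lower order terms of the asymptotic expansion of Tian--Yau--Zelditch}, Amer. J. Math. 122 (2000).
\bibitem{MM} X. Ma and G. Marinescu, \emph{Holomorphic Morse inequalities and Bergman kernels}, Progress in Mathematics 254, Birkh\"auser, 2007.
\bibitem{Ti} G. Tian, \emph{On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. 32 (1990).
\bibitem{Ze} S. Zelditch, \emph{Szeg\H{o} kernels and a theorem of Tian}, Internat. Math. Res. Notices (1998), no. 6.
\end{thebibliography}
\end{document}
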